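\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem{Rem}{Remark}
\newtheorem{lem}{Lemma}
\newcommand{\PP}{{\bf P}}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\pf}{\noindent{\it proof)}\ }

\begin{document}
\title{\bf Rational Curves on Arbitrary Calabi-Yau\\ and General Type Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Lefschetz theorem for the space of irreducible rational curves of any degree on an arbitrary hypersurface of degree $k\geq N$ in $\PP^{N-1}$. The hypersurface need not be general or smooth. There are two main consequences. First, such a hypersurface contains an irreducible rational curve of degree $d=p_1\cdots p_s$ ($p_i$ prime) whenever the expected dimension of these curves is at least $\sum(4p_i-3)$. Thus every hypersurface of general type contains rational curves of almost all degrees permitted by the dimension count, and every Calabi-Yau hypersurface contains rational curves of degree exponential in its dimension. Second, on a Calabi-Yau hypersurface of dimension at least four, every rational curve is algebraically equivalent to a multiple of a line. By a theorem of Clemens, this is false in dimension three.
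\end{abstract}

\section{Introduction}
Rational curves of degree $d$ on a hypersurface $X$ of degree $k$ in $\PP^{N-1}$ are expected to move in a family of dimension
\begin{equation}
e_d=N-5-(k-N)d.
\label{exp}
\end{equation}
We study what this number says about the curves that actually lie on $X$ when $N-k\leq 0$, that is, when $X$ is Calabi-Yau or of general type. Throughout the paper, a {\it rational curve} is a reduced and irreducible projective curve of geometric genus zero. It may be singular.

The virtual side of this question is well understood. Jinzenji \cite{J} attached a Gauss-Manin system to Givental's hypergeometric equation \cite{Giv} for all $N$ and $k$, and identified its coefficients with his virtual structure constants. The generalized mirror transformation, established in \cite{CG} and \cite{Ir}, converts these into the structure constants $L_m^{N,k,d}$ of quantum cohomology. For $N-k\leq0$, the selection rule of \cite{J} allows $L_m^{N,k,d}$ to be non-zero only when
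\[
2+(k-N)d\leq m\leq N-3.
\]
This interval is non-empty exactly when $e_d\geq0$.

These numbers do not show that a given $X$ contains even one rational curve of degree $d$. Multiple covers contribute to them, and for general type hypersurfaces this contribution is complicated already in degree two \cite{JNS}, \cite{HT}. Moreover, a curve on a general hypersurface can become reducible or multiple on a special one. In large degree, even the dimension of the space of rational curves on a general quintic threefold is the subject of Clemens' conjecture.

Our approach avoids all questions of dimension and transversality. We show that, below degree $e_d$, the compactly supported cohomology of the space of rational curves on $X$ is the same as for $\PP^{N-1}$. We then find the first non-zero group for $\PP^{N-1}$. Its degree is
\begin{equation}
\ell(d):=\sum_{i=1}^{s}(4p_i-3)\qquad(d=p_1\cdots p_s,\ \ p_i\mbox{ prime}).
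\label{ell}
\end{equation}
This group comes from the boundary formed by the multiple covers. So the multiple covers, which obscure the meaning of the Gromov-Witten invariants, force the existence of curves which are not multiple covers.

The non-vanishing in degree $\ell(d)$ shows that {\it every} $X$ contains a rational curve of degree $d$ when $e_d\geq\ell(d)$. For $d=1$ this is the classical theorem that every hypersurface of degree at most $2N-5$ contains a line. For any $d$, our bound on $k$ is within $4$ of the bound $e_d\geq0$.

The vanishing in degree $0$ gives a bend-and-break theorem which needs no positivity of $-K_X$. If $e_d\geq1$, then every rational curve of degree $d$ can be moved through effective cycles on $X$ to a multiple of a line. On a Calabi-Yau hypersurface of dimension at least four, this applies in all degrees.

We do not prove Clemens' conjecture. Nor do we prove that the degrees of the rational curves on a fixed smooth Calabi-Yau hypersurface are unbounded.

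Section 2 fixes the notation, states the theorems and compares them with earlier work. Section 3 contains the proofs, followed by the applications to the cases $N-k=0$ and $N-k<0$.

\section{Rational Curves on Projective Hypersurfaces}
\subsection{Notation}
We work over $\C$ with the classical topology, and cohomology has coefficients in $\Q$. We write $\PP=\PP^{N-1}$ with $N\geq3$.

It costs nothing to allow several equations. Let $X\subset\PP$ be the common zero set of forms $F_1,\dots,F_r$ of positive degrees $k_1,\dots,k_r$. Our only assumption is
\begin{equation}
k:=k_1+\cdots+k_r\geq N.
\label{nonfano}
\end{equation}
For $d\geq0$ we put
\[
e_d:=N-4-r-(k-N)d,
\]
which is (\ref{exp}) when $r=1$. By (\ref{nonfano}), the sequence $e_d$ is non-increasing.

\begin{defi}
Let $\Ch_d(X)$ be the set of effective $1$-cycles of degree $d$ on $X$ all of whose components are rational curves. Let $R_d(X)\subset\Ch_d(X)$ be the set of rational curves of degree $d$ on $X$.
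\end{defi}

The set $\Ch_d(X)$ is a closed algebraic subset of the Chow variety \cite{Ko}, because it is a finite union of images of products of the projective spaces of stable maps $\overline{M}_{0,0}(X,d_i)$. The subset $R_d(X)$ is open. Its complement is
\begin{equation}
\partial_d(X):=\bigcup_{0<j<d}\bigl(\Ch_j(X)+\Ch_{d-j}(X)\bigr).
\label{bdry}
\end{equation}

The function (\ref{ell}) satisfies $\ell(1)=0$ and $\ell(uv)=\ell(u)+\ell(v)$. Since $u+v\leq uv$ for $u,v\geq2$, induction gives
\begin{equation}
\ell(d)\leq4d-3\quad\mbox{for all }d,\qquad
\ell(d)\leq4d-6\quad\mbox{for composite }d.
\label{ellbound}
\end{equation}

\subsection{Statement of the Results and Relation to Earlier Work}
Our first theorem concerns existence.

\begin{theorem}\label{exist}
Let $d\geq1$ and $a\geq0$, and assume that $e_d\geq\ell(d)+a$. Then every linear subspace of codimension $a$ in $\PP$ meets a rational curve of degree $d$ contained in $X$. In particular, $R_d(X)$ is non-empty if $e_d\geq\ell(d)$.
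\end{theorem}

\begin{Rem}\label{sharp}
Let $r=1$. A smooth rational curve of degree $d\leq k+2$ imposes $kd+1$ independent conditions on forms of degree $k$ \cite{GLP}. Hence a general hypersurface contains no such curve when $e_d<0$.

On the other hand, $e_d\geq0$ is not sufficient in Theorem \ref{exist}. A very general quintic surface or sextic threefold contains no rational curves \cite{Cl2}, \cite{V}. The cone over it is a hypersurface with $k=N$, with $e_d=0$ or $e_d=1$ respectively, and its only rational curves are lines.
\end{Rem}

The second theorem concerns degeneration.

\begin{theorem}\label{conn}
If $d\geq1$ and $e_d\geq1$, then $\Ch_d(X)$ is non-empty and connected. In particular, every rational curve of degree $d$ on $X$ is algebraically equivalent to $dL$, where $L$ is any line on $X$.
\end{theorem}

Both come from the following Lefschetz theorem and a pointed version of it.

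\begin{theorem}\label{lef}
Let $d\geq1$.

{\rm(i)} The restriction map
\[
H^i_c(R_d(\PP))\longrightarrow H^i_c(R_d(X))
\]
is bijective for $i<e_d$ and injective for $i=e_d$.

{\rm(ii)} We have $H^i_c(R_d(\PP))=0$ for $i<\ell(d)$. The dimension of $H_c^{\ell(d)}(R_d(\PP))$ is the number $\nu(d)\geq1$ of ordered factorizations of $d$ into primes.
\end{theorem}

For lines, these are results of a classical kind. Existence and connectedness are due to Barth and Van de Ven \cite{BV}, and a Lefschetz theorem for varieties of linear subspaces is due to Debarre and Manivel \cite{DM}. In higher degree, most earlier work assumes that $X$ is general, or that $k$ is small compared with $N$. See \cite{HRS} for general Fano hypersurfaces, \cite{Fu} for curves of low degree on general hypersurfaces, and \cite{RY} for very general hypersurfaces of general type. Browning and Sawin \cite{BS} computed compactly supported cohomology of spaces of rational curves on smooth affine hypersurfaces of very low degree.

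The closest predecessor of Theorem \ref{conn} is due to Tian and Zong \cite[Theorem 6.2]{TZ}. They showed that rational curves on a possibly singular complete intersection are algebraically equivalent to sums of lines when $N-k\geq2$. Like them, and like \cite{Giv}, we compactify the space of maps by a projective space of tuples of binary forms. They remove the locus of constant maps by Hartshorne's connectedness theorem. This requires that locus to have dimension smaller than the expected dimension of the whole space, which fails for $N-k\leq0$. We remove base points and multiple covers by an induction in compactly supported cohomology, where the dimensions of these loci play no role.

The computation in Theorem \ref{lef}(ii) is similar in spirit to Chen's study \cite{Ch} of spaces of irreducible polynomials. Here composition takes the place of multiplication.

\section{Lefschetz Theorem for Rational Curves}
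\subsection{The First Non-zero Cohomology Group}
\begin{defi}
For a complex variety $Y$, possibly reducible, let $\iota(Y)$ be the least $i$ with $H^i_c(Y)\neq0$. Let $\beta(Y)$ be the dimension of this group. We put $\iota(\emptyset)=\infty$.
\end{defi}

\begin{lem}\label{basic}
{\rm(a)} If $Z\subset Y$ is closed, then
\[
\iota(Y)\geq\min\{\iota(Z),\iota(Y\setminus Z)\},\qquad
\iota(Y\setminus Z)\geq\min\{\iota(Y),\iota(Z)+1\}.
\]

{\rm(b)} If $E\to Y$ is a fibre bundle with fibre $T$ and connected structure group, then $\iota(E)=\iota(Y)+\iota(T)$. If these numbers are finite, then $\beta(E)=\beta(Y)\beta(T)$.

{\rm(c)} If $Y$ is smooth and quasi-projective of pure dimension $D$, and is a union of $c$ affine open subsets, then $\iota(Y)\geq D-c+1$.
\end{lem}

\pf Part (a) follows from the exact sequence
\[
H_c^{i-1}(Z)\to H_c^i(Y\setminus Z)\to H^i_c(Y)\to H^i_c(Z).
\]
In (b), the Leray spectral sequence has $E_2^{pq}=H^p_c(Y)\otimes H^q_c(T)$. Its corner term at $(p,q)=(\iota(Y),\iota(T))$ survives.

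For $c=1$, part (c) is the theorem of Andreotti and Frankel \cite{AF} combined with Poincar\'e duality. For $c>1$, write $Y=Y_1\cup Y_2$, where $Y_1$ is a union of $c-1$ affine open sets and $Y_2$ is affine. Then $Y_1\cap Y_2$ is also a union of $c-1$ affine open sets. We conclude by induction from the exact sequence
\[
H^i_c(Y_1)\oplus H^i_c(Y_2)\to H^i_c(Y)\to H_c^{i+1}(Y_1\cap Y_2).
\]
Q.E.D.

\medskip
We will apply (b) to principal bundles under $PGL_2$ and under the group $G$ of automorphisms of $\PP^1$ which fix $\infty$. The first group has real dimension $6$ and retracts onto $SO(3)$. The second is homeomorphic to $\C^*\times\C$. Both have $\iota=3$ and $\beta=1$.

The next lemma is known \cite{CCMM}, \cite{FW}. We include a short proof.

\begin{lem}\label{based}
For $n\geq2$ and $d\geq1$, let $A^n_d$ be the space of morphisms $\PP^1\to\PP^{n-1}$ of degree $d$ with a prescribed value at $\infty$. Then
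\[
\iota(A_d^n)=2n(d-1)+3,\qquad\beta(A^n_d)=1.
\]
\end{lem}

\pf Take the prescribed value to be $(1:\cdots:1)$. Let $V_d\cong\C^{nd}$ be the space of $n$-tuples of monic polynomials of degree $d$ in $t$. Then $A^n_d$ is the open set of those $f\in V_d$ whose set $Z(f)$ of common roots is empty.

For $0\leq j\leq d$, consider the finite map
\[
\pi_j:\C^j\times V_{d-j}\to V_d,\qquad(z,g)\mapsto(t-z_1)\cdots(t-z_j)\,g.
\]
Let $K^j$ be the summand of $\pi_{j*}\Q$ on which permutations of the $z_i$ act by their sign. An alternating function vanishes on tuples with a repeated entry. So the stalk of $K^j$ at $f$ is $\bigwedge^j\Q^{Z(f)}$.

Omitting $z_i$ and multiplying $g$ by $t-z_i$ defines a map over $V_d$. The alternating sums of the pull-backs by these maps make $K^0\to K^1\to\cdots\to K^d$ a complex. Its stalk at $f$ is the augmented cochain complex of the simplex with vertex set $Z(f)$, which is exact if $Z(f)\neq\emptyset$. Therefore $K^\bullet$ is a resolution of the extension by zero of the constant sheaf on $A^n_d$.

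The group $H^*_c(V_d,K^j)$ is the sign part of $H^*_c(\C^j\times V_{d-j})$. Permutations preserve the orientation, so this group is zero for $j\geq2$. For $j=0$ it is $\Q$ in degree $2nd$, and for $j=1$ it is $\Q$ in degree $2n(d-1)+2$. These degrees are different, so the differential between them is zero. Hence $H^*_c(A^n_d)$ has one generator in degree $2n(d-1)+3$ and one in degree $2nd$. Q.E.D.

\subsection{Multiple Covers}
Let $\Lambda\subset\PP$ be a non-empty linear subspace of codimension $a$, and let $\hat\Lambda\subset\C^N$ be the corresponding vector subspace. We use three spaces
\[
S_d^\Lambda\subset M_d^\Lambda\subset Q_d^\Lambda.
\]
\begin{itemize}
\item $Q^\Lambda_d$ is the projective space of non-zero $N$-tuples $f$ of binary forms of degree $d$ with $f(\infty)\in\hat\Lambda$. The value $f(\infty)=0$ is allowed. Its dimension is $N(d+1)-1-a$.
\item $M^\Lambda_d$ is the open subset of tuples without a common zero. Its points are the morphisms $\PP^1\to\PP$ of degree $d$ which send $\infty$ into $\Lambda$.
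\item For $d\geq1$, $S^\Lambda_d$ is the set of those morphisms which are birational onto their image.
\end{itemize}
For a subset $Y\subset Q^\Lambda_d$, let $Y(X)$ be the closed subset of those $f\in Y$ for which all the binary forms $F_i(f)$ vanish identically. Put
\[
Y':=Y\setminus Y(X).
\]

For a divisor $m$ of $d$, let $B^m\subset M_d^\Lambda$ be the set of morphisms which have degree $m$ onto their image. Thus $B^1=S^\Lambda_d$, and $M^\Lambda_d$ is the disjoint union of the $B^m$.

\begin{lem}\label{luroth}
{\rm(a)} For every $m\mid d$, the union of the $B^{m'}$ with $m\mid m'\mid d$ is Zariski closed in $M^\Lambda_d$. In particular, $B^m$ is locally closed and $S_d^\Lambda$ is open.

{\rm(b)} We have $\beta(B^m)=\beta(S^\Lambda_{d/m})$ and
\[
\iota(B^m)=\iota(S^\Lambda_{d/m})+4m-4,\qquad
\iota((B^m)')=\iota((S^\Lambda_{d/m})')+4m-4.
\]
\end{lem}

\pf Put $b=d/m$. Let $\mathrm{Gr}$ be the Grassmannian of two-dimensional spaces $W$ of binary forms of degree $m$. Let $W^b$ be the span of the products of $b$ elements of $W$. A basis $h_0,h_1$ of $W$ satisfies no non-zero homogeneous relation, since such a relation would split into linear factors. So $W^b$ has dimension $b+1$ for every $W$. It follows that
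\[
I^m:=\{(W,f)\in\mathrm{Gr}\times M^\Lambda_d\ :\ f_1,\dots,f_N\in W^b\}
\]
is Zariski closed, and the projection $I^m\to M_d^\Lambda$ is proper.

If $(W,f)\in I^m$, then $f=g(h_0,h_1)$ for a unique tuple $g$ of forms of degree $b$. Since $f$ has no common zero, $h=(h_0:h_1)$ is a morphism of degree $m$, and $g$ has no common zero. Hence the degree of $f$ onto its image is a multiple of $m$. Conversely, every $f\in B^m$ factors through the normalization of its image, which is $\PP^1$ by L\"uroth's theorem. So the image of $I^m$ contains $B^m$. The union in (a) is therefore the union of the images of the $I^{m'}$ with $m\mid m'$, and it is closed.

If $f\in B^m$, then $g$ is birational onto its image. So $h$ is determined by $f$ up to an automorphism of its target, and $W$ is unique. Over $B^m$, the projection from $I^m$ is thus a proper bijection, and hence a homeomorphism.

Consequently $B^m$ carries a $\PP^1$-bundle, whose fibre at $f$ is the target of the morphism defined by $W$. The image of $\infty$ is a section of this bundle. A factorization $f=g\circ h$ with $\deg h=m$ and $h(\infty)=\infty$ is the same thing as an isomorphism of the pointed fibre with $(\PP^1,\infty)$. Therefore
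\[
S^\Lambda_{b}\times A^2_m\to B^m,\qquad(g,h)\mapsto g\circ h
\]
is a principal $G$-bundle. The maps $g$ and $g\circ h$ have the same image, so the inverse image of $(B^m)'$ is $(S_b^\Lambda)'\times A^2_m$. Now (b) follows from Lemma \ref{basic}(b), because $\iota(A^2_m)-\iota(G)=4m-4$ by Lemma \ref{based}. Q.E.D.

\medskip
We can now find the first non-zero group for the ambient space.

\begin{prop}\label{ambient}
For all $d\geq1$, we have $\iota(S^\Lambda_d)=\ell(d)+3$ and $\beta(S_d^\Lambda)=\nu(d)$.
\end{prop}

\pf Evaluation at $\infty$ makes $M^\Lambda_d$ a bundle over $\Lambda$ with fibre $A^N_d$. Its structure group is the stabilizer of a point in $PGL_N$, which is connected. By Lemmas \ref{basic}(b) and \ref{based},
\begin{equation}
\iota(M^\Lambda_d)=2N(d-1)+3,\qquad\beta(M^\Lambda_d)=1.
\label{mor}
\end{equation}
This settles $d=1$, since $S_1^\Lambda=M_1^\Lambda$.

Let $d\geq2$ and argue by induction. For $m>1$, Lemma \ref{luroth} gives
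\[
\iota(B^m)=\ell(d/m)+4m-1=\ell(d)+4m-1-\ell(m).
\]
This equals $\ell(d)+2$ if $m$ is prime. By (\ref{ellbound}), it is at least $\ell(d)+5$ if $m$ is composite.

Let $B=M_d^\Lambda\setminus S_d^\Lambda$, and let $B^*\subset B$ be the union of the $B^m$ with $m$ composite. By Lemma \ref{luroth}(a), $B^*$ is closed, and adding its strata in decreasing order of $m$ gives a filtration by closed subsets. Hence $\iota(B^*)\geq\ell(d)+5$.

By the same lemma, each $B^p$ with $p$ prime is closed in $B\setminus B^*$. So $B\setminus B^*$ is the topological disjoint union of these sets, and
\[
H^i_c(B)\cong\bigoplus_{p\mid d}H^i_c(B^p)\qquad(i\leq\ell(d)+4).
\]
Therefore $\iota(B)=\ell(d)+2$ and $\beta(B)=\sum_{p\mid d}\nu(d/p)=\nu(d)$.

Finally, $2N(d-1)\geq6d-6>4d-3\geq\ell(d)$. By (\ref{mor}), we have $H^i_c(M^\Lambda_d)=0$ for $i\leq\ell(d)+3$. In this range the connecting map $H_c^{i-1}(B)\to H^i_c(S^\Lambda_d)$ is bijective, and the proposition follows. Q.E.D.

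\subsection{Proof of the Main Theorems}
We now estimate the cohomology of the space of maps whose image does {\it not} lie in $X$. This space is smooth for every $X$.

\begin{prop}\label{vanish}
For every $\Lambda$ of codimension $a$ and every $d\geq1$,
\[
\iota((S_d^\Lambda)')\geq e_d+4-a.
\]
\end{prop}

\pf We prove this bound successively for $Q$, $M$ and $S$.

\smallskip
{\it Step 1: all tuples.} Let $d\geq0$. The form $F_i(f)$ has $k_id+1$ coefficients, and each is a homogeneous polynomial of degree $k_i$ in the coefficients of $f$. So $(Q_d^\Lambda)'$ is a union of $kd+r$ affine open subsets of the projective space $Q^\Lambda_d$, some of which may be empty. Lemma \ref{basic}(c) gives
\begin{equation}
\iota((Q^\Lambda_d)')\geq N(d+1)-a-(kd+r)=e_d+4-a.
\label{stepone}
\end{equation}

{\it Step 2: removal of base points.} We claim that
\begin{equation}
\iota((M^\Lambda_d)')\geq e_d+4-a.
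\label{steptwo}
\end{equation}
We use induction on $d$, for all $\Lambda$ simultaneously. For $d=0$ we have $M_0^\Lambda=Q_0^\Lambda$, and the claim is (\ref{stepone}).

For $1\leq j\leq d$, let $\PP^j$ be the projective space of binary forms $h$ of degree $j$. The multiplication map
\[
\PP^j\times Q^{\PP}_{d-j}\to Q_d^{\PP},\qquad(h,g)\mapsto hg
\]
is proper. Its image is the closed set of tuples whose greatest common divisor has degree at least $j$. It restricts to a proper bijection, and hence a homeomorphism, from $\PP^j\times M_{d-j}^{\PP}$ onto the locus where this degree is exactly $j$.

Since $F_i(hg)=h^{k_i}F_i(g)$, the tuple $hg$ satisfies the equations of $X$ if and only if $g$ does. Also, $hg\in Q_d^\Lambda$ if and only if $h(\infty)=0$ or $g\in M^\Lambda_{d-j}$. Thus the closed subset $(Q^\Lambda_d)'\setminus(M_d^\Lambda)'$ of $(Q_d^\Lambda)'$ has a filtration by closed subsets whose successive differences are homeomorphic to
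\[
\PP^{j-1}\times(M^{\PP}_{d-j})'\quad\mbox{and}\quad\C^j\times(M^\Lambda_{d-j})'\qquad(1\leq j\leq d).
\]
By induction, each of these has
\[
\iota\geq e_{d-j}+4-a\geq e_d+4-a.
\]
The last inequality is where we use $k\geq N$. Now (\ref{steptwo}) follows from (\ref{stepone}) and Lemma \ref{basic}(a).

\smallskip
{\it Step 3: removal of multiple covers.} We use induction on $d$ again. For $d=1$, the proposition is (\ref{steptwo}). For $d\geq2$, the closed subset $(M^\Lambda_d)'\setminus(S_d^\Lambda)'$ has a filtration by closed subsets with successive differences $(B^m)'$, $m>1$. By Lemma \ref{luroth}(b) and induction,
\[
\iota((B^m)')\geq\iota((S_{d/m}^\Lambda)')\geq e_{d/m}+4-a\geq e_d+4-a.
\]
We conclude by (\ref{steptwo}) and Lemma \ref{basic}(a). Q.E.D.

\medskip
\noindent{\bf Proof of Theorem \ref{exist})}\\
Let $\Lambda$ be the given subspace. It is non-empty, because $a\leq e_d<N-1$. Put $i=\ell(d)+3$ and consider the exact sequence
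\[
H^i_c((S^\Lambda_d)')\to H^i_c(S^\Lambda_d)\to H^i_c(S_d^\Lambda(X)).
\]
The hypothesis says that $i<e_d+4-a$, so the first group is zero by Proposition \ref{vanish}. The second group is non-zero by Proposition \ref{ambient}. Hence $S^\Lambda_d(X)$ is non-empty. The image of any of its members is a rational curve of degree $d$ which lies in $X$ and meets $\Lambda$. Q.E.D.

\medskip
\noindent{\bf Proof of Theorem \ref{lef})}\\
We first check that $S_d^{\PP}\to R_d(\PP)$ is a principal $PGL_2$-bundle. The cycle map $\overline{M}_{0,0}(\PP,d)\to\Ch_d(\PP)$ is proper. If a stable map without markings has reducible domain, then its dual tree has at least two leaves, and neither is contracted. So the inverse image of $R_d(\PP)$ consists exactly of the maps from $\PP^1$ which are birational onto their image. This locus maps bijectively, and hence homeomorphically, onto $R_d(\PP)$. Its points have no automorphisms, so it carries a universal $\PP^1$-bundle \cite[Theorem 2]{FP}. The space $S_d^{\PP}$ is the associated principal bundle.

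Part (ii) now follows from Proposition \ref{ambient} and Lemma \ref{basic}(b). In the same way, Proposition \ref{vanish} with $a=0$ gives
\[
\iota(R_d(\PP)\setminus R_d(X))\geq e_d+1.
\]
Part (i) follows from the exact sequence of the closed subset $R_d(X)$ of $R_d(\PP)$. Q.E.D.

\medskip
\noindent{\bf Proof of Theorem \ref{conn})}\\
We have $e_j\geq1$ for all $j\leq d$, so we can use induction on $d$. The space $\Ch_1(X)=R_1(X)$ is compact, and $R_1(\PP)$ is a Grassmannian. Theorem \ref{lef}(i) gives $H^0(R_1(X))=\Q$, which settles $d=1$. Fix a line $L\subset X$.

Let $d\geq2$. By induction, each set $\Ch_j(X)+\Ch_{d-j}(X)$ in (\ref{bdry}) is connected. All of them contain $dL$, so $\partial_d(X)$ is connected.

Suppose that $\Ch_d(X)$ has a connected component disjoint from $\partial_d(X)$. This component is a compact open subset of $R_d(X)$, so $H^0_c(R_d(X))\neq0$. But $e_d>0$ and $\ell(d)>0$, so Theorem \ref{lef} gives
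\[
H^0_c(R_d(X))\cong H^0_c(R_d(\PP))=0.
\]
This contradiction shows that $\Ch_d(X)$ is connected. Any two points of a connected projective algebraic set are joined by a chain of curves. Hence the corresponding cycles are algebraically equivalent. Q.E.D.

\begin{Rem}
Theorem \ref{exist} holds over every algebraically closed field. One uses \'etale cohomology with coefficients in $\Q_l$, where $l$ is invertible in the field, and Artin's vanishing theorem in Lemma \ref{basic}(c). The proper bijections in Lemma \ref{luroth} and in Step 2 are universal homeomorphisms, so they preserve \'etale cohomology. The rest of the proof is unchanged.
\end{Rem}

\subsection{Calabi-Yau Case ($N-k=0$)}
Here $e_d=n-3$ for all $d$, where $n=N-1-r$ is the dimension of the complete intersection.

\begin{cor}\label{cy}
Let $X\subset\PP^{N-1}$ be a complete intersection of dimension $n$ with $k=N$, possibly singular.

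{\rm(i)} If $n\geq4$, then every rational curve on $X$, of any degree, is algebraically equivalent to a multiple of a fixed line.

{\rm(ii)} $X$ contains a rational curve of each degree $d\leq n/4$, and of each degree $2^s$ with $0\leq s\leq(n-3)/5$.
\end{cor}

\pf Part (i) is Theorem \ref{conn}. Part (ii) follows from Theorem \ref{exist}, the bound (\ref{ellbound}), and $\ell(2^s)=5s$. Q.E.D.

\medskip
For smooth $X$, part (i) says that the homologically trivial combinations of rational curves vanish in the Griffiths group. On a very general quintic threefold, they generate a subgroup of infinite rank \cite{Cl1}. So the hypotheses $n\geq4$ and $e_d\geq1$ cannot be weakened.

For the quintic threefold, a pencil supplies the missing dimension. More generally, the following holds for all $k\geq N$.

\begin{theorem}
Let $F_0,\dots,F_b$ be linearly independent forms of degree $k\geq N$. For $\lambda\in\PP^b$, put $X_\lambda=\{\sum\lambda_jF_j=0\}$. Define $e_d$ by {\rm(\ref{exp})}, and let
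\[
{\cal R}_d:=\{(C,\lambda)\in R_d(\PP)\times\PP^b\ :\ C\subset X_\lambda\}.
\]
If $e_d+b\geq\ell(d)$, then ${\cal R}_d$ is non-empty. If $e_d+b\geq1$ and $d\geq2$, then no connected component of ${\cal R}_d$ is compact.
\end{theorem}

\pf In the proof of Proposition \ref{vanish}, take $\Lambda=\PP$ and multiply $Q_d^\PP$, $M_d^\PP$ and $S_d^\PP$ by $\PP^b$. A prime now denotes the open set where $\sum\lambda_jF_j(f)$ is not identically zero. The $kd+1$ coefficients of this form are sections of the ample line bundle ${\cal O}(k,1)$, so their non-vanishing loci are affine. Hence the bound (\ref{stepone}) increases by $b$. The maps in Steps 2 and 3 do not change $\lambda$, and these steps apply as before. We obtain
\[
\iota\bigl((R_d(\PP)\times\PP^b)\setminus{\cal R}_d\bigr)\geq e_d+b+1.
\]
Also $\iota(R_d(\PP)\times\PP^b)=\ell(d)$. Thus $H_c^{\ell(d)}({\cal R}_d)\neq0$ under the first hypothesis, and $H^0_c({\cal R}_d)=0$ under the second. Q.E.D.

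\medskip
In particular, let $C$ be a rational curve of degree at least two on a quintic threefold, and choose any pencil containing this quintic. Then $C$ belongs to a connected family of curves in members of the pencil which contains a reducible or multiple curve.

\subsection{General Type Hypersurfaces ($N-k<0$)}
Let $r=1$ and $N<k\leq2N-5$. The selection rule permits exactly the degrees
\[
1\leq d\leq D:=\left\lfloor\frac{N-5}{k-N}\right\rfloor.
\]
When $D$ is large, almost all of them occur on every hypersurface.

\begin{cor}
Let $X\subset\PP^{N-1}$ be any hypersurface of degree $k$, with $N<k\leq2N-5$.

{\rm(i)} $X$ contains a rational curve of each degree $d\leq(N-2)/(k-N+4)$.

{\rm(ii)} $X$ contains a rational curve of some degree $d$ with $D-10\sqrt D\leq d\leq D$.

{\rm(iii)} For $D\geq2$, the number of $d\leq D$ such that $X$ contains no rational curve of degree $d$ is at most $cD/\sqrt{\log D}$. Here $c$ is an absolute constant.
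\end{cor}

\pf The inequality in (i) is equivalent to $e_d\geq4d-3$. So (i) follows from Theorem \ref{exist} and (\ref{ellbound}).

For $d\leq D$ we have $e_d\geq(k-N)(D-d)\geq D-d$. Hence the degree $d$ occurs whenever
\begin{equation}
\ell(d)\leq D-d.
\label{occur}
\end{equation}
If $D\leq100$, then $d=1$ satisfies (ii). Otherwise put $u=\lfloor\sqrt D\rfloor-4$ and $d=u^2$. Then
\[
\ell(d)\leq8u-6<8u+16\leq D-d,\qquad d>(\sqrt D-5)^2.
\]
This proves (ii).

For (iii), let $\pi(D)$ be the number of primes up to $D$. The exponent of $p$ in $D!$ is at most $D/(p-1)$, so
\[
\sum_{d\leq D}\ell(d)=\ell(D!)\leq\sum_{p\leq D}\frac{4p-3}{p-1}\,D\leq5D\,\pi(D).
\]
Let $T$ be a positive integer. If (\ref{occur}) fails, then $d>D-T$ or $\ell(d)>T$. There are at most $T+5D\pi(D)/T$ such $d\leq D$. Take $T=\lceil\sqrt{D\pi(D)}\,\rceil$ and apply Chebyshev's estimate $\pi(D)=O(D/\log D)$. Q.E.D.

\medskip
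\noindent{\bf Example}\\
We have $\ell(2)=5$, and a rational curve of degree two is a smooth conic. So every hypersurface in $\PP^{N-1}$ with $N\leq k\leq(3N-10)/2$ contains a smooth conic. By Remark \ref{sharp}, a general hypersurface with $k>(3N-5)/2$ contains none.

For $N=105$ and $k=106$, we have $D=100$ and $e_d=100-d$. Every hypersurface of degree $106$ in $\PP^{104}$ contains rational curves of all degrees up to $20$. It also contains rational curves of degrees $48$, $54$, $56$, $60$ and $64$, for which $\ell$ takes the values $29$, $32$, $40$, $36$ and $30$.

\end{document}
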